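\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem*{ThrmAOne}{Theorem A1}
\newtheorem*{ThrmATwo}{Theorem A2}
\newtheorem*{ThrmB}{Theorem B}
\newtheorem*{ThrmC}{Theorem C}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\def\bbc{\mathbb{C}}\def\bbr{\mathbb{R}}\def\bbq{\mathbb{Q}}
\def\bbh{\mathbb{H}}\def\bbb{\mathbb{B}}\def\bba{\mathbb{A}}
\def\fg{\mathfrak{g}}\def\fk{\mathfrak{k}}\def\fp{\mathfrak{p}}
\def\fu{\mathfrak{u}}\def\fh{\mathfrak{h}}\def\fn{\mathfrak{n}}\def\fa{\mathfrak{a}}
\def\cT{\mathcal{T}}\def\cW{\mathcal{W}}\def\cM{\mathcal{M}}
\def\tif{\tilde{f}}\def\Ybar{\overline{Y}}\def\dbar{\bar\partial}
\def\ad{\operatorname{ad}}\def\Ad{\operatorname{Ad}}\def\Aut{\operatorname{Aut}}
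\def\End{\operatorname{End}}\def\Gr{\operatorname{Gr}}\def\pr{\mathrm{pr}}
\def\PU{\mathrm{PU}}\def\ext{\mathrm{ext}}\def\rF{\mathrm{F}}

\begin{document}

\title{Modular embeddings in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study modular embeddings of varieties of any dimension into arbitrary connected Shimura varieties. A map from a projective variety of general type is shown to be covered by a modular embedding exactly when the cotangent bundle of the source is abstractly isomorphic to a direct summand of the pulled-back cotangent bundle of the target. For a non-compact source the criterion is that the logarithmic cotangent sequence splits. It follows that field automorphisms of $\bbc$ permute modular embeddings. Finally we prove that every non-uniform lattice in $\PU(n,1)$ with $n\ge2$, arithmetic or not, has a modular embedding, and we determine the Galois action on its principal congruence subgroups.
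\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent A modular embedding of a Fuchsian lattice gives rise to a map $f\colon C\to S$ from a curve to a quaternionic Shimura variety. The cotangent bundle of $S$ is a sum of line bundles $\cM_j$, and Kucharczyk \cite{Ku} proved that $f$ arises in this way if and only if some $f^*\cM_j$ is isomorphic, algebraically or just topologically, to the (logarithmic) canonical bundle of $C$. He deduced that $\Aut\bbc$ permutes modular embeddings, and determined the Galois action on principal congruence subgroups of triangle groups. Here we allow sources of any dimension and targets of any type.

Throughout, $S=\varGamma\backslash X$ is a connected Shimura variety with $\varGamma$ neat, and $Y$ is a smooth connected quasi-projective variety of dimension $n\ge1$. For a morphism $f\colon Y\to S$ with lift $\tif\colon\tilde Y\to X$, let $X_f\subseteq X$ be the smallest special subdomain containing the image of $\tif$.

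\begin{Definition}
The map $f$ is \emph{covered by a modular embedding} if there is a product decomposition $X_f=X_1\times X_2$ such that $\pr_1\circ\tif\colon\tilde Y\to X_1$ is a biholomorphism.
\end{Definition}

This holds in particular if the projection of $\tif$ to a factor of $X$ itself is a biholomorphism, since that factor is then also a factor of $X_f$. For curves and $X=\bbh^r$ we recover the usual notion. Examples are provided by weakly special subvarieties, by triangle groups and Teichm\"uller curves (see \cite{Ku}), and by Deligne--Mostow lattices \cite{CW}.

\subsubsection*{Geometry of modular embeddings}
A factor $X_1$ of $X_f$ determines a direct summand $\cM_1$ of $f^*\Omega^1_S$, the cotangent bundle along $X_1$. As in \cite{Ku} we treat projective and non-projective sources separately.

\begin{ThrmAOne}
Let $Y$ be projective and of general type, and let $f\colon Y\to S$ be a morphism. The following are equivalent:
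\begin{enumerate}
\item $f$ is covered by a modular embedding.
\item $\Omega^1_Y$ is isomorphic to a direct summand of $f^*\Omega^1_S$.
\item $c_1(\cM_1)=c_1(\Omega^1_Y)$ in $\mathrm H^2(Y,\bbr)$ for some $n$-dimensional factor $X_1$ of $X_f$.
\end{enumerate}
\end{ThrmAOne}

The isomorphism in (ii) is not required to have anything to do with $df$. Nor is it assumed that $f$ is an immersion or that $Y$ is locally symmetric; both are part of the conclusion. Some hypothesis on $Y$ is needed, as a constant map from an abelian variety shows.

For a compactification $\Ybar=Y\cup D$ we denote canonical extensions of Hodge bundles by a subscript $\ext$.

\begin{ThrmATwo}
Let $Y$ be of logarithmic general type and let $f\colon Y\to S$ be a morphism. The following are equivalent, where in (ii) and (iii) we allow $Y$ to be replaced by a finite \'etale covering:
\begin{enumerate}
\item $f$ is covered by a modular embedding.
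\item For some compactification, the natural map $(f^*\Omega^1_S)_\ext\to\Omega^1_{\Ybar}(\log D)$ has a right inverse.
\item For some compactification and some $n$-dimensional factor $X_1$ of $X_f$ we have $c_1(\cM_{1,\ext})=c_1(\Omega^1_{\Ybar}(\log D))$ in $\mathrm H^2(\Ybar,\bbr)$.
\end{enumerate}
\end{ThrmATwo}

Both theorems are proved in Section~\ref{Subs:Criteria}. The behaviour at infinity in (ii) is essential, because the cotangent sequence of every immersion of an affine variety splits. Theorem~\ref{Thm:Factor} keeps track of a prescribed factor and contains Theorems A1 and A2 of \cite{Ku}.

The closest earlier results are the following. For curves in $\mathcal A_g$, M\"oller and Viehweg \cite[Theorem~1.2]{MV}, building on \cite{VZ}, showed that the logarithmic cotangent sequence splits exactly for Kobayashi geodesics. In higher dimension, compact submanifolds with split tangent sequence were shown to be totally geodesic by Mok \cite{Mok2} in ball quotients, and by Mok and Ng \cite{MN} in irreducible locally symmetric spaces when the submanifold is characteristic or of large dimension. Numerical characterisations of totally geodesic subvarieties of $\mathcal A_g$ are given in \cite{MVZ,CGT}.

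\subsubsection*{Field automorphisms}
The conjugate of a connected Shimura variety is again one, and condition (ii) of Theorem A2 is algebraic.

\begin{ThrmB}
If $f\colon Y\to S$ is covered by a modular embedding, then so is $\tau f\colon\tau Y\to\tau S$ for every $\tau\in\Aut\bbc$.
\end{ThrmB}

This is part of Theorem~\ref{Thm:Conj} below.

\subsubsection*{Congruence subgroups}
Only countably many Fuchsian lattices have modular embeddings. In higher dimension the situation is different. Let $\varLambda\subset\PU(n,1)$ be a torsion-free lattice with $n\ge2$. Its trace field $k=\bbq(\operatorname{tr}\Ad\varLambda)$ is a totally real number field, and $\Ad\varLambda$ generates an $\mathfrak o_k$-order $\mathcal O$. For a non-zero ideal $\fa$ put $\varLambda(\fa)=\{\lambda\mid\Ad\lambda-1\in\fa\mathcal O\}$.

\begin{ThrmC}
Let $\varLambda$ as above be non-uniform.
\begin{enumerate}
\item $\varLambda$ has a modular embedding: there are a connected Shimura datum with domain $X=\bbb^n\times X_2$, an inclusion of $\varLambda$ in one of its arithmetic groups, and an equivariant holomorphic map $\bbb^n\to X$ whose first coordinate is the identity.
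\item Let $\tau\in\Aut\bbc$. Then $\tau(\varLambda\backslash\bbb^n)=\varLambda'\backslash\bbb^n$ for a lattice $\varLambda'$ with trace field $\tau(k)$, and for every $\fa$ there is an isomorphism of coverings
\[\tau(\varLambda(\fa)\backslash\bbb^n)\cong\varLambda'(\tau\fa)\backslash\bbb^n.\]
\end{enumerate}
\end{ThrmC}

This is proved in Section~\ref{Subs:Ball}. With Margulis's arithmeticity theorem, (i) shows that every irreducible non-compact locally symmetric variety of dimension at least two has a modular embedding. Previously it was known that complex hyperbolic lattices have \emph{generalised} modular embeddings, whose targets are period domains rather than Shimura varieties \cite{BU}; compare the discussion in \cite{St}. For cocompact lattices in dimension two see Langer and Simpson \cite{LS}.

We do not know whether Theorem C holds for all cocompact lattices. Nor do we know whether an abstract direct summand suffices in Theorem A2, or a subsheaf in Theorem A1.

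\subsubsection*{Outline}
Section 2 proves the central criterion for $Y$ to be locally symmetric. Section 3 shows that a logarithmic splitting is automatically bounded, which makes that criterion applicable when $Y$ is not compact. In Section 4 we pass from local symmetry to modular embeddings. Section 5 treats Galois conjugation and ball quotients.

\subsubsection*{Notation}
Compactifications are smooth and projective, with simple normal crossings boundary $D$. As in \cite{Ku}, $\varGamma$ contains the image of a congruence subgroup of the simply connected group. The unit disc is $\Delta$. Repeated indices are summed, and $C$ denotes a positive constant that may change from line to line.

\section{Uniformisation and Higgs fields}

\subsection{Bounded symmetric domains}
Let $x\in X$, and let $K$ be its stabiliser in the identity component of $\Aut X$. The complexified Lie algebra of $\Aut X$ is graded as $\fg=\fp^-\oplus\fk\oplus\fp^+$, where $V=\fp^+$ is the tangent space at $x$. The subalgebras $\fp^\pm$ are abelian and dual to each other under the Killing form $B$. Let $\xi\mapsto\xi^*$ be minus the conjugation with respect to the compact form, so that $\langle\xi,\xi'\rangle=B(\xi,\xi'^*)$ is a Hermitian inner product, with norm $|\cdot|$.

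Harish-Chandra coordinates centred at $x$ identify $X$ with the open unit ball of a norm $\|\cdot\|$ on $V$. This is the Kobayashi norm, so holomorphic maps do not increase it. We have
\begin{equation}\label{Eq:Norm}
|[v,\alpha]|^2\le2\|v\|^2|\alpha|^2\qquad(v\in\fp^+,\ \alpha\in\fp^-).
\end{equation}
A \emph{tripotent} is an element $e\in V$ with $[[e,e^*],e]=2e$. Put $V_0(e)=\{v\in V\mid[v,e^*]=0\}$. We use the following facts from \cite[\S\S3, 5, 6]{Lo}.
\begin{itemize}
\item[(T1)] If $e\ne0$ and $v_0\in V_0(e)$, then $\|\zeta e+v_0\|=\max(|\zeta|,\|v_0\|)$. Every $v$ with $\|v\|=1$ is uniquely $e(v)+v_0$, with $e(v)$ a tripotent, $v_0\in V_0(e(v))$ and $\|v_0\|<1$. A tripotent $e'\in V_0(e)$ gives a tripotent $e+e'$ with $V_0(e+e')=V_0(e)\cap V_0(e')$.
\item[(T2)] A holomorphic map $\Delta\to\overline X$ that meets $e+(X\cap V_0(e))$ has its image in this set.
\item[(T3)] The tripotents with $V_0(e)=0$ form one $K$-orbit, the set of extreme points of $\overline X$.
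\item[(T4)] Every $w$ with $\|w\|=1$ is of the form $v+b$, with $v$ a minimal tripotent, $b\in V_0(v)$ and $\|b\|\le1$. The disc $\Delta v$ is totally geodesic.
\end{itemize}

\subsection{Higgs fields}
Via $f\colon Y\to S$ the adjoint representation defines a polarised variation of Hodge structure on $Y$. We again write $\fp^-,\fk,\fp^+$ for its Hodge bundles, which are associated with a principal $K_\bbc$-bundle. Then $\fp^+=f^*T_S$, and the Higgs field $\theta=\theta_i\,dz^i$ is $df$. If $\nabla$ is the Chern connection, the flat connection is $\nabla+\ad(\theta+\theta^*)$. Hence holomorphic local sections $\sigma$ satisfy
\begin{equation}\label{Eq:Curv}
\dbar_j\nabla_i\sigma=[[\theta_i,\theta_j^*],\sigma].
\end{equation}
We say that a holomorphic map $\vartheta\colon T_Y\to\fp^+$ is \emph{admissible} if there are a smooth $\fk$-valued $(1,0)$-form $a$ and a smooth $\fp^-$-valued $(0,1)$-form $\eta$ such that $\nabla'=\nabla+\ad a$ satisfies
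\begin{equation}\label{Eq:Adm}
\dbar_j\nabla'_i\sigma=[[\vartheta_i,\eta_j],\sigma]
\end{equation}
for holomorphic $\sigma$. Thus $\theta$ is admissible with $a=0$.

\begin{Lemma}\label{Lem:Deform}
Let $Y$ be projective and let $t\colon T_Y\to\fp^+$ be holomorphic. Then $\theta+\varepsilon t$ is admissible for all but finitely many $\varepsilon\in\bbc$.
\end{Lemma}

\begin{proof}
Let $\mathcal A$ be the graded Lie algebra of smooth forms with values in the adjoint bundle. It carries the anticommuting differentials $D''=\dbar+\ad\theta$ and $D'=\nabla^{1,0}+\ad\theta^*$. Give a $(p,q)$-form with values in $\fp^-$, $\fk$, $\fp^+$ the weight $p+1$, $p$, $p-1$ respectively. Then $D''$ preserves the weight and $D'$ raises it by one. By Simpson's formality lemma \cite[Lemma~2.2]{Si} the inclusion $(\ker D',D'')\to(\mathcal A,D'')$ is a quasi-isomorphism, and hence so is its part of weight zero.

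Since $\fp^+$ is abelian, $\varepsilon t$ is a Maurer--Cartan element of weight zero over $\bbc[\varepsilon]/(\varepsilon^m)$, for every $m$. By the equivalence theorem \cite[Theorem~2.4]{GM}, a gauge transformation of weight zero carries it into $\ker D'$. Transporting $D'$ back, we obtain an operator $\nabla^{1,0}+\ad(a+\eta)$, with $a,\eta$ of the above types, that anticommutes with $\dbar+\ad(\theta+\varepsilon t)$. In particular $\dbar\eta=0$, and the equation
\[[\theta+\varepsilon t,\eta]=[\theta,\theta^*]\quad\text{in }\mathrm H^1(Y,\Omega^1_Y\otimes\fk),\qquad\eta\in\mathrm H^1(Y,\fp^-),\]
is solvable modulo every power of $\varepsilon$. This is a finite linear system. It is therefore solvable over $\bbc[[\varepsilon]]$, hence over $\bbc(\varepsilon)$, and hence for all but finitely many complex $\varepsilon$. A representative of a solution, and a $\dbar$-primitive of the difference of the two sides, give \eqref{Eq:Adm}.
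\end{proof}

\subsection{A criterion for local symmetry}
The next proof uses minimal reductive reductions of principal bundles, an idea that goes back to Bogomolov \cite{Bo}.

\begin{Proposition}\label{Prop:Symmetric}
Let $Y$ carry a complete K\"ahler metric $\omega$ of finite volume with $\operatorname{Ric}\omega=-\omega$, for which $\theta$ is bounded. Let $\vartheta$ be bounded and admissible, with $a$ bounded, and suppose that $\vartheta$ has a bounded holomorphic left inverse $P$. Then the universal covering of $(Y,\omega)$ is a bounded symmetric domain.
\end{Proposition}

\begin{proof}
\emph{Step 1: reduction of the structure group.} Consider the product of the $K_\bbc$-bundle with the frame bundle of $T_Y$. It has structure group $L=K_\bbc\times\mathrm{GL}_n(\bbc)$ and a smooth subbundle of unitary frames. Call a holomorphic reduction $\mathcal Q$ to a reductive subgroup $H\subseteq L$ \emph{bounded} if every fibre of $\mathcal Q$ contains a frame that differs from a unitary one by an element of a fixed compact subset of $L$. Choose a bounded reduction with $H$ minimal. After conjugation, $H$ is stable under taking adjoints.

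Let $W$ be a representation of $L$ and let $\sigma$ be a bounded holomorphic section of the associated bundle, viewed as an equivariant map $\mathcal Q\to W$. Every $H$-invariant polynomial in $\sigma$ is a bounded holomorphic function on $Y$, hence constant. So $\sigma$ takes values in one fibre of $W\to W/\!/H$. This fibre contains a unique closed orbit $H/H'$, with $H'$ reductive, and by Luna's slice theorem \cite{Lu} it maps equivariantly to $H/H'$. We obtain a further reduction to $H'$, which is bounded because $\sigma$ is. By minimality $H'=H$.

Thus the orbit closure of every value of $\sigma$ contains one and the same point $\sigma^\natural\in W^H$. Applying this to direct sums, we see that $\sigma\mapsto\sigma^\natural$ commutes with all equivariant polynomial operations. Conversely, every element of $W^H$ defines a bounded holomorphic section.

\emph{Step 2: some holomorphic tensors.} Put $t=\vartheta^\natural=(t_1,\dots,t_n)$ and $Q=P^\natural$, so that $Qt=\mathrm{id}$. The tensor $s=(s^i)=(t_i^*)\in\bbc^n\otimes\fp^-$ is also $H$-invariant, so it defines a bounded holomorphic section of $T_Y\otimes\fp^-$. Put
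\[c=[\vartheta_i,s^i],\qquad c_0=c^\natural=\sum_i[t_i,t_i^*].\]
The element $c_0$ is semisimple. For $\xi\in\fp^-$ we have $\langle[c_0,\xi],\xi\rangle=-\sum_i|[t_i,\xi]|^2$, so the kernel of $\ad c_0$ on $\fp^-$ commutes with the image of $t$.

Let $\fn$ be the Lie algebra of bounded holomorphic sections $\nu$ of $\fk$ with $\nu^\natural=0$. It is normalised by $c_0$ and contains $c-c_0$. The associative algebra generated by $\ad\fn$ is killed by $\natural$, so it consists of pointwise nilpotent operators and is nilpotent. Conjugating step by step along the lower central series of $\fn$, we find $\gamma\in\exp(\ad\fn)$ with $c=\gamma(c_0+\nu)$, where $\nu\in\fn$ commutes with $c_0$. The generalised kernel $\mathcal N$ of $\ad c$ on $\fp^-$ is therefore $\gamma(\ker\ad c_0)$.

Replace $t$ and $Q$ by $\gamma t$ and $Q\gamma^{-1}$, keeping $s$ and $c$. Then $Qt=\mathrm{id}$ and $[\mathcal N,t(T_Y)]=0$. Since $\ad c$ has constant eigenvalues, there is a polynomial $p$ such that $1-p(\ad c)\ad c$ maps $\fp^-$ into $\mathcal N$.

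\emph{Step 3: the curvature.} Let $g_{i\bar j}$ be the metric and let $R_{i\bar j}=\dbar_j\nabla_i$, acting on holomorphic vector fields, be its curvature. The Einstein equation, \eqref{Eq:Adm} and $[\eta_j,s^i]=0$ give
\[\dbar_j(\nabla'_is^i)=g_{l\bar j}s^l+[[\vartheta_i,\eta_j],s^i]=g_{l\bar j}s^l+[c,\eta_j].\]
Apply $p(\ad c)$ and put $u=p(\ad c)\nabla'_is^i$. We get
\begin{equation}\label{Eq:Eta}
\eta_j=\dbar_ju-g_{l\bar j}\,p(\ad c)s^l+\xi_j\qquad\text{with }\xi_j\in\mathcal N.
\end{equation}
Next apply \eqref{Eq:Adm} to $\sigma=t(w)$, with $w$ a holomorphic vector field, and compose with $Q$:
\[R_{i\bar j}=Q\circ\ad[\vartheta_i,\eta_j]\circ t-\dbar_j(Q\nabla'_it).\]
Substitute \eqref{Eq:Eta}. The term $\xi_j$ contributes nothing, because both $\vartheta_i$ and $\xi_j$ commute with $t(w)$. Hence
\begin{equation}\label{Eq:R}
R_{i\bar j}=g_{l\bar j}A^l_i+\dbar_j\varphi_i,
\end{equation}
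where $A^l_i=-Q\ad[\vartheta_i,p(\ad c)s^l]\,t$ and $\varphi_i=Q\ad[\vartheta_i,u]\,t-Q\nabla'_it$.

\emph{Step 4: integration.} Choose cut-off functions $\chi$ with compact support that tend to $1$, with $\sup|d\chi|\to0$. Let $\sigma$ be a bounded holomorphic section of a bundle whose mean curvature is bounded by $M$. Bochner's formula, multiplied by $\chi^2$ and integrated, gives $\int|\nabla\sigma|^2\le M\int|\sigma|^2$.

For $s$ and $t$ this shows that $\varphi$ is square integrable. The tensor $A$ is a bounded holomorphic section of $\End(T_Y\otimes T_Y)$, where $M=0$; so $A$ is parallel. By the Bianchi identity and the Einstein equation, $R$ is $\dbar^*$-closed as a $(0,1)$-form with values in $\Omega^1_Y\otimes\End T_Y$. Thus \eqref{Eq:R} gives $\dbar^*\dbar\varphi=0$. Integration by parts yields $\int\chi^2|\dbar\varphi|^2\le C\int|d\chi|^2|\varphi|^2$, so $\dbar\varphi=0$.

Therefore $R$ is parallel. The universal covering is a Hermitian symmetric space with negative Ricci curvature, as claimed.
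\end{proof}

In the non-compact case the metric is supplied by the next lemma, whose proof follows the exhaustion method of \cite{MY}.

\begin{Lemma}\label{Lem:KE}
Let $f$ be a finite immersion and let $\omega_0$ be the pullback of the invariant metric of $S$. Suppose that $\theta$ has a holomorphic left inverse $P$ that is bounded for $\omega_0$. Then $Y$ has a complete K\"ahler metric $\omega$ of finite volume with $\operatorname{Ric}\omega=-\omega$ and $C^{-1}\omega_0\le\omega\le C\omega_0$.
\end{Lemma}

\begin{proof}
The metric $\omega_0$ is complete, and its Ricci and holomorphic sectional curvatures are bounded above by a negative constant. It has finite volume, since by the Schwarz lemma it is dominated by a metric of Poincar\'e type.

A component $Y^\sharp$ of $Y\times_SX$ is finite over $X$, hence Stein. Exhaust it by smooth strongly pseudoconvex domains $Y_m$. By Cheng and Yau \cite{CY}, each $Y_m$ has a complete metric $\omega_m$ with $\operatorname{Ric}\omega_m=-\omega_m$. Royden's Schwarz lemma \cite{Ro} gives $\omega_0\le C\omega_m$, with $C$ independent of $m$.

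The transpose of $\bigwedge^nP$ embeds the canonical bundle of $Y$ in $\bigwedge^n\fp^-$. The induced metric corresponds to a volume form $\Psi$ that is uniformly equivalent to $\omega_0^n$. As curvature decreases in subbundles, $i\partial\dbar\log\Psi\le C\omega_0$.

Fix $y\in Y^\sharp$ and centre Harish-Chandra coordinates at its image. Let $r$ be the Hermitian norm of the coordinate vector, scaled by a fixed constant so that $\{r\le1\}$ is compact in $Y^\sharp$. For large $m$, the function $(1-r^2)^{2n}\omega_m^n/\Psi$ attains a maximum on $\{r<1\}$. At that point
\[\omega_m=i\partial\dbar\log\omega_m^n\le i\partial\dbar\log\Psi-2n\,i\partial\dbar\log(1-r^2)\le C(1-r^2)^{-2}\omega_0,\]
so the maximum is at most $C$. Evaluating at $y$ gives $\omega_m^n\le C\omega_0^n$ there, and with the lower bound this gives $\omega_m\le C\omega_0$.

By the interior estimates for the Monge--Amp\`ere equation, a subsequence converges smoothly to a K\"ahler--Einstein metric equivalent to $\omega_0$. The limit is complete, hence unique by the Schwarz lemma for volume forms. It therefore descends to $Y$.
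\end{proof}

\section{Shimura varieties near the boundary}

\subsection{Canonical extensions}
Fix a compactification $\Ybar$. As $\varGamma$ is neat, the local monodromies are unipotent. Let $\cT$ be the canonical extension of $\fp^+$, that is, the corresponding graded piece of Deligne's extension of the flat bundle. Then $\theta$ extends to a map $T_{\Ybar}(-\log D)\to\cT$, and $f$ extends to a map from $\Ybar$ to the Baily--Borel compactification $S^*$. We recall four standard facts; see \cite[Chapter~III]{AMRT}, \cite{Sch,Mu}, and for (B3) \cite[\S5]{CKS} and \cite{Ka}.

(B1) Let $D=\{q_1\cdots q_r=0\}$ near a point $y_0$, let $N_1,\dots,N_r$ be the logarithms of the monodromies, and let $F$ be the rational boundary component above the image of $y_0$. Write $X$ as a Siegel domain
\[X=\{(u,w,z)\in U_\bbc\times\bbc^m\times F\mid\operatorname{Im}u-h_z(w,w)\in\mathcal C\}.\]
Then $N_i\in\overline{\mathcal C}$ and $\sum N_i\in\mathcal C$. The map $f$ lifts to $\bigl(\sum\frac{\log q_i}{2\pi i}N_i+u(q),w(q),z(q)\bigr)$, with $u,w,z$ holomorphic at $y_0$. The coordinate vector fields form a frame of $\cT$.

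(B2) Let $E$ be a connected component of an intersection of components of $D$, let $E^\circ$ be its open stratum, and let $N$ be the sum of the corresponding $N_i$. The weight filtration of $N$ induces subbundles $\cW_{-2}\subseteq\cW_{-1}\subseteq\cW_0=\cT|_E$. We have a map $g\colon E^\circ\to S_F$ to a stratum of $S^*$. At all points of $E$ that map to $S_F$, the bundle $\cW_{-2}$ is spanned by the $\partial_u$, and $\cW_{-1}$ by the $\partial_u$ and $\partial_w$.

On $E^\circ$ we have $\Gr_0=g^*T_{S_F}$, and $\Gr_{-2}$ is unitary flat. The bundle $\Gr_{-1}$ is the quotient Hodge bundle of a polarised variation of type $\{(-1,0),(0,-1)\}$ that, on the universal covering, comes from $F$. The Hodge metrics on these three bundles have logarithmic growth along $E\smallsetminus E^\circ$.

(B3) Put $x_i=-\log|q_i|$ and $x_{r+1}=1$. There are a holomorphic frame $(b_\alpha)$ of $\cT$ near $y_0$ and integers $l_j(\alpha)\in\{-2,-1,0\}$ with the following properties. Along $q_1=\dots=q_j=0$, the bundle $\cW_l$ is spanned by the $b_\alpha$ with $l_j(\alpha)\le l$. On the sector $x_1\ge\dots\ge x_r\ge1$, the Hodge metric is uniformly equivalent to the metric in which the frame is orthogonal and $|b_\alpha|^2=\prod_j(x_j/x_{j+1})^{l_j(\alpha)}$.

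(B4) For every factor $X_1$ of $X$ the line bundle $\det\cM_{1,\ext}$ is nef, and its top self-intersection number is the integral of the top power of its Chern form. For $X_1=X$ it is the pullback of an ample $\bbq$-line bundle on $S^*$.

\subsection{Logarithmic splittings are bounded}

\begin{Proposition}\label{Prop:Bounded}
Suppose that $\theta\colon T_{\Ybar}(-\log D)\to\cT$ has a left inverse $P$. Then $f$ is a finite immersion, and $P$ is bounded for the metric $\omega_0$.
\end{Proposition}

\begin{proof}
Along $q_i=0$ the vector $\theta(q_i\partial/\partial q_i)$ is a multiple of $N_i$, so $N_i\ne0$. Hence $D$ maps to $S^*\smallsetminus S$, and $f$ is a proper immersion. It remains to bound the endomorphism $\Pi=\theta P$ of $\cT$. We first show that it preserves the filtration on every stratum $E$.

\emph{Step 1: $\Pi$ preserves $\cW_{-1}$.} Modulo $\cW_{-1}$, the image of $\Pi$ over $E^\circ$ lies in $dg(T_{E^\circ})$. It therefore suffices to show, first for $\mathcal B=\Gr_{-2}$ and then for $\mathcal B=\Gr_{-1}$, that every homomorphism $\phi\colon\mathcal B\to\Gr_0$ on $E$ with image in $dg(T_{E^\circ})$ vanishes.

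Suppose $\phi\neq0$. Choose a smooth locally closed subvariety $Z\subseteq E^\circ$ such that $g|_Z$ is an immersion, $dg(T_Z)=dg(T_{E^\circ})|_Z$ and $\phi|_Z\ne0$. Let $\|\phi\|$ be the operator norm from the Hodge norm to the Kobayashi norm. It has logarithmic growth on $Z$. By (B4), some power of the extension of $g^*\det\Omega^1_{S_F}$ to a compactification of $Z$ has a non-zero section $\sigma$ vanishing on the boundary. Thus, for $\varepsilon>0$, the function $\|\phi\|\,|\sigma|^\varepsilon$ attains a positive maximum at some point $y$.

Let $z$ be Harish-Chandra coordinates on $F$ centred at $g(y)$. Choose a unit vector $b\in\mathcal B_y$ for which $v=\phi(b)$ has norm $\|\phi\|$, and a linear form $\ell$ of norm one with $\ell(v)=\|v\|$. We can extend $b$ to a local holomorphic section with
\[|b|^2\le(1-\|z\|^2)^{-1}.\]
This is clear for $\Gr_{-2}$. For $\Gr_{-1}$ the period map sends $F$ to a ball of matrices $M$, the metric on $\mathcal B$ is $(1-MM^*)^{-1}$, and $\|M\|\le\|z\|$ by the Schwarz lemma.

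Since $\ell$ maps $F$ to $\Delta$, the function
\[\log|\ell(\phi(b))|-\log(1-|\ell(z)|^2)-\log|b|+\varepsilon\log|\sigma|\]
is at most $\log(\|\phi\|\,|\sigma|^\varepsilon)$, with equality at $y$. So it has a local maximum at $y$. But its Levi form in the direction of $Z$ that maps to $v$ is at least $(1-\frac12-\varepsilon C)\|v\|^2$, with $C$ independent of $\varepsilon$. For small $\varepsilon$ this is a contradiction.

\emph{Step 2: $\Pi$ preserves $\cW_{-2}$.} Let $\Phi$ be a component of a general fibre of $E\to S^*$. It is smooth and projective, and lies above a point $z_0\in F$. The local lifts of $f$ along $\Phi$ differ by elements of $\varGamma$ that fix $z_0$ and $N$. The stabiliser of $(z_0,N)$ in the Levi quotient of the parabolic group of $F$ is compact, so by neatness these elements lie in the unipotent radical. Taking $z_0$ as base point of $F$, the form $h=h_{z_0}$ is Hermitian, with $h(\nu,\nu)\ne0$ for $\nu\ne0$, and these elements act above $z_0$ by
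\[(u,w)\mapsto(u+2ih(w,\lambda)+\mathrm{const},\ w+\lambda).\]

Let $\xi$ be one of the fields $\partial_u$; it is a global section of $\cW_{-2}|_\Phi$. By Step 1 we may write $\Pi\xi=(\mu,\nu,0)$, with $\mu$ and $\nu$ holomorphic on the universal covering of $\Phi$. They transform by $(\mu,\nu)\mapsto(\mu+2ih(\nu,\lambda),\nu)$. Hence $\nu$ is constant, and $\mu-2ih(\nu,w)$ is a single-valued pluriharmonic function on $\Phi$, so it is constant too. Applying $\dbar$ gives $h(\nu,dw)=0$ on $\Phi$.

On the other hand $\Pi\xi$ lies in the image of $\theta$ and has no $z$-component. So at a general point of $\Phi$ we have $\nu\in dw(T_\Phi)$. Thus $h(\nu,\nu)=0$, and $\nu=0$.

\emph{Step 3: the estimate.} Work on a sector as in (B3). The matrix entry $\Pi_{\beta\alpha}$ contributes
\[|\Pi_{\beta\alpha}|^2\prod_j(x_j/x_{j+1})^{l_j(\beta)-l_j(\alpha)}\]
to $|\Pi|^2$. This is bounded if no exponent is positive. Otherwise let $j$ be the first index with a positive exponent. The product is then at most $x_j^2$. By Steps 1 and 2, $\Pi_{\beta\alpha}$ vanishes on $q_1=\dots=q_j=0$, so it is $O(e^{-x_j})$. Finitely many sectors cover a punctured neighbourhood of $D$, and the proposition follows.
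\end{proof}

\section{Geometry of modular embeddings}

\subsection{Maps from locally symmetric varieties}
In this subsection $Y=\varLambda\backslash\mathcal D$, where $\mathcal D$ is a bounded symmetric domain and $\varLambda$ is a lattice. The first lemma integrates over minimal discs, in the manner of Mok's metric rigidity theorems \cite{Mok1}.

\begin{Lemma}\label{Lem:Isometry}
Let $\psi\colon\mathcal D\to X$ be holomorphic and equivariant for a homomorphism $\varLambda\to\Aut X$. Suppose there is a bounded surjective holomorphic bundle map $P\colon\psi^*T_X\to T_Y$ over $Y$. Then $\|d\psi(w)\|=\|w\|$ for all tangent vectors $w$.
\end{Lemma}

\begin{proof}
We may assume that $\varLambda$ lies in the identity component of $\Aut\mathcal D$. Let $M\to Y$ be the bundle of minimal tripotents. It is a finite union of locally homogeneous spaces, with a finite invariant measure. For $(y,v)\in M$ let $u(y,v)>0$ be the squared norm of the linear form $\langle P(\cdot),v\rangle$.

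The tangent line of the disc $\Delta v$ is parallel in $T_{\mathcal D}$. So along this disc $u$ is, up to a constant, the squared norm of a holomorphic section of $T_\Delta\otimes\psi^*\Omega^1_X$. By \eqref{Eq:Norm} and \eqref{Eq:Curv}, at the centre of the disc
\[\partial_\zeta\dbar_\zeta\log u\ge2-2\|d\psi(v)\|^2\ge0.\]
Thus $u$ is subharmonic along all these discs, and so is at most its average over circles of a fixed radius. This averaging is a mean of right translations by elements of $\mathrm{SU}(1,1)$, so it preserves the integral over $M$. Hence $u$ equals its averages and is harmonic along the discs. It follows that $\|d\psi(v)\|=1$.

Now let $w=v+b$ be as in (T4). The vectors $d\psi(v\pm b)$ have norm at most one and their mean has norm one. So $\|d\psi(w)\|=1$.
\end{proof}

For a non-zero subspace $T\subseteq V$, call $v\in T$ \emph{terminal} if $\|v\|=1$ and $T\cap V_0(e(v))=0$.

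\begin{Lemma}\label{Lem:Linear}
Suppose that $T+V_0(e(v))=V$ for every terminal $v$. Then there is a decomposition $X=X_1\times X_2$ such that $T$ projects isometrically onto the tangent space of $X_1$.
\end{Lemma}

\begin{proof}
If a unit vector $v\in T$ is not terminal, move it in a direction of $T\cap V_0(e(v))$ until its component in $V_0(e(v))$ has norm one. By (T1) this enlarges $e(v)$ and strictly shrinks $V_0(e(v))$. After finitely many steps we reach a terminal vector.

Let $e_0$ be the tripotent of a terminal vector. Let $\mathcal E$ be the set of $e\in Ke_0$ such that $T$ meets $e+(\overline X\cap V_0(e))$. It is non-empty and closed. For $e\in\mathcal E$ the above procedure gives a terminal vector $v=e+e'+v_0$ with $e(v)=e+e'$ and $e'\in V_0(e)$. By hypothesis $T+V_0(e+e')=V$, so in particular $T+V_0(e)=V$. Choose $w\in T$ with $w-e'\in V_0(e+e')$. For small $\varepsilon>0$, (T1) shows that $v-\varepsilon w$ lies in $e+(X\cap V_0(e))$. So $T$ meets this relatively open set transversally, and $\mathcal E$ is open. As $K$ is connected, $\mathcal E=Ke_0$. Counting dimensions, $V_0(e)$ is a complement of $T$ for every $e\in Ke_0$.

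Now $V_0(e_0)$ is the lowest eigenspace of $\ad[e_0,e_0^*]$ on $V$, so it is stable under a parabolic subgroup of $K_\bbc$. Its $K$-orbit in the Grassmannian is thus a connected projective variety. It lies in the affine space of complements of $T$, so it is a point. Therefore $V_0(e_0)$ is $K$-invariant, and is the tangent space of a factor $X_2$.

Let $X_1$ be the complementary factor. Then $T$ is the graph of a linear map from the tangent space of $X_1$ to that of $X_2$. This map sends $Ke_0$ into $\overline{X}_2$. By (T3) applied to $X_1$, it has norm at most one.
\end{proof}

We shall use the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite[Theorem~1.1]{MPT}. It says the following. Let $W\subseteq X\times S$ be algebraic, and let $U$ be a component of the intersection of $W$ with the graph of $X\to S$. If $\dim W<\dim U+\dim S$, then $U$ projects into a proper weakly special subvariety of $S$.

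\begin{Proposition}\label{Prop:Modular}
If $Y$ is locally symmetric and $df$ preserves Kobayashi norms, then $f$ is covered by a modular embedding.
\end{Proposition}

\begin{proof}
The inclusion $X_f\subseteq X$ preserves Kobayashi norms, so we may assume $X=X_f$. Passing to finite coverings, we may assume that $S=\prod S_i$, where the $S_i$ belong to $\bbq$-simple groups. Choose $y\in\mathcal D$ such that $x=\tif(y)$ is Hodge generic. By \cite[Theorem~4.3]{Moo}, the weakly special subvarieties through the image of $x$ are fibres of projections to subproducts. Centre Harish-Chandra coordinates at $y$ and $x$, and put $T=df(T_yY)\subseteq V$.

Let $v=df(w)$ be terminal, and put $e=e(v)$ and $\psi(\zeta)=\tif(\zeta w)$ for $\zeta\in\Delta$. The map $\psi(\zeta)/\zeta$ sends $\Delta$ to $\overline X$ and $0$ to $v$. By (T2), $\psi(\zeta)\in\zeta e+V_0(e)$.

Let $I$ be the set of $i$ for which $\psi$ projects non-trivially to $S_i$, and let $S_I$, $X_I$, $V_I$ be the corresponding subproducts. We identify $S_I$ with the fibre through the image of $x$. The image of $\psi$ lies in no proper weakly special subvariety of $S_I$. In $X_I$ it lies in the algebraic set $A=X_I\cap(\bbc e+V_0(e))$.

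Let $Y'$ be the Zariski closure of the disc $\Delta w$ in $Y$. It maps into $S_I$, so its Zariski tangent space at the image of $y$ injects into $T\cap V_I$. The Ax--Schanuel theorem for $W=A\times\overline{f(Y')}$ gives
\[1+\dim V_I\le\dim W\le1+\dim(V_0(e)\cap V_I)+\dim(T\cap V_I).\]
Since $T\cap V_0(e)=0$, it follows that $V_I\subseteq T+V_0(e)$. The other factors of $V$ lie in $V_0(e)$, because $e\in V_I$. So $T+V_0(e)=V$.

By Lemma~\ref{Lem:Linear}, the derivative at the origin of some projection $\pr_1\circ\tif\colon\mathcal D\to X_1$ is a surjective linear isometry. By Cartan's uniqueness theorem this projection is a biholomorphism.
\end{proof}

\subsection{The criteria}\label{Subs:Criteria}
We return to arbitrary $Y$ and begin with a prescribed factor.

\begin{Theorem}\label{Thm:Factor}
Let $Y$ be of logarithmic general type, and let $X=X_1\times X_2$ with $\dim X_1=n$. Then $\pr_1\circ\tif$ is a biholomorphism if and only if some finite \'etale covering of $Y$ has a compactification on which the following equivalent conditions hold:
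\begin{enumerate}
\item The natural map $\cM_{1,\ext}\to\Omega^1_{\Ybar}(\log D)$ is an isomorphism.
\item These two bundles are isomorphic.
\item They have the same first Chern class in $\mathrm H^2(\Ybar,\bbr)$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Clearly (i) $\Rightarrow$ (ii) $\Rightarrow$ (iii). Under (iii) the nef bundle $\det\cM_{1,\ext}$ is big, so by (B4) the map $\pr_1\circ\tif$ has rank $n$ somewhere. The determinant of the map in (i) is then a non-zero section of a numerically trivial line bundle. It has no zeros, which gives (i).

Assume (i). Then $P=(\pr_1\theta)^{-1}\pr_1$ is a left inverse of $\theta$ on $\Ybar$. By Proposition~\ref{Prop:Bounded}, Lemma~\ref{Lem:KE} and Proposition~\ref{Prop:Symmetric} with $\vartheta=\theta$, the variety $Y$ is locally symmetric and $P$ is bounded for the symmetric metric. By Lemma~\ref{Lem:Isometry}, the derivative of $\pr_1\circ\tif$ is an isometry. So this map is a biholomorphism by Cartan's theorem.

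Conversely, let $\pr_1\circ\tif$ be a biholomorphism. By the Schwarz lemma $Y$ has finite volume, so $\pi_1(Y)$ is a lattice in $\Aut X_1$. By Margulis's theorem we may assume, after a finite covering, that $Y$ is a product of neat arithmetic quotients and of ball quotients with unipotent cusps. These have smooth projective toroidal compactifications \cite{AMRT,Mok3}. On their product the logarithmic cotangent bundle is the canonical extension of $\Omega^1_Y$ \cite[\S3]{Mu}; the local computation at a cusp of a ball quotient does not use arithmeticity. This gives (i).

The algebraic structure on $Y$ that comes from this compactification is the given one. Indeed $f$ is algebraic for both structures by Borel's extension theorem, and finite by Proposition~\ref{Prop:Bounded}.
\end{proof}

\begin{proof}[Proof of Theorem A2]
The map $f$ factors through a connected Shimura variety uniformised by $X_f$. Applying Theorem~\ref{Thm:Factor} to this variety shows that (i) and (iii) are equivalent. They imply (ii), because $\cM_{1,\ext}$ is a direct summand of $(f^*\Omega^1_S)_\ext$: it comes from a direct summand of the adjoint variation.

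Assume (ii), and let $P$ be the corresponding left inverse of $\theta$. As in the last proof, $Y$ is locally symmetric and $P$ is bounded. Lemma~\ref{Lem:Isometry} and Proposition~\ref{Prop:Modular} give (i).
\end{proof}

\begin{proof}[Proof of Theorem A1]
Under (i) we have $\Omega^1_Y\cong\cM_1$, which gives (ii) and (iii). Condition (iii) implies (i) by Theorem A2.

Assume (ii), so that there are maps $t\colon T_Y\to\fp^+$ and $P\colon\fp^+\to T_Y$ with $Pt=\mathrm{id}$. Then $\Omega^1_Y$ is nef, so $Y$ contains no rational curves. Being of general type, $Y$ therefore has ample canonical bundle, and by the theorem of Aubin and Yau it has a K\"ahler--Einstein metric.

The endomorphism $P\theta$ of $T_Y$ has constant eigenvalues. By this and Lemma~\ref{Lem:Deform} we can choose $\varepsilon$ such that $\vartheta=\theta+\varepsilon t$ is admissible and $P\vartheta=P\theta+\varepsilon$ is invertible. Proposition~\ref{Prop:Symmetric} shows that $Y$ is locally symmetric. Now Lemma~\ref{Lem:Isometry}, which does not require $P$ to be compatible with $df$, applies to $\tif$. Proposition~\ref{Prop:Modular} gives (i).
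\end{proof}

\section{Galois conjugation}

\subsection{Galois conjugates of modular embeddings}
Let $G$ be the adjoint group of the Shimura datum and let $\tau\in\Aut\bbc$. We use the following results of Kazhdan, Borovoi, Milne and Shih; see \cite{Mi1,Mi2}, and \cite[\S5]{Ku} for an account of the quaternionic case.

There is a connected Shimura datum $(G',X')$, with $G'$ an inner form of $G$, together with an isomorphism $G(\bba^f)\cong G'(\bba^f)$. The conjugate by $\tau$ of the congruence tower of $(G,X)$ is equivariantly isomorphic to that of $(G',X')$. This isomorphism identifies the adjoint bundles, with their brackets, connections and Hodge filtrations. If $G=\operatorname{Res}_{k/\bbq}H$, then $G'=\operatorname{Res}_{k/\bbq}H'$ and all identifications respect the action of $k$.

Being covered by a modular embedding depends only on the map between universal coverings. So we may shrink $\varGamma$ and assume that both $S$ and $\tau S$ have neat level.

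\begin{Theorem}\label{Thm:Conj}
If $f$ is covered by a modular embedding, then so is $\tau f$. Suppose moreover that $X=X_1\times X_2$ and that $\pr_1\circ\tif$ is a biholomorphism. Then $\tau\cM_1$ is the cotangent bundle along a factor $X_1'\simeq X_1$ of $X'$, and the lift of $\tau f$ projects biholomorphically to $X_1'$.
\end{Theorem}

\begin{proof}
The variety $Y$ is locally symmetric, hence of logarithmic general type, and therefore so is $\tau Y$. Deligne's extension is the unique algebraic logarithmic extension with nilpotent residues, and the Hodge subbundles extend by saturation. Hence $\tau$ carries canonical extensions to canonical extensions, and preserves condition (ii) of Theorem A2. This proves the first assertion.

The factor $X_1$ corresponds to a flat subbundle of ideals in the adjoint bundle of $S$. Its conjugate is a flat subbundle of ideals whose fibre is an isomorphic filtered Lie algebra. It therefore corresponds to a factor $X_1'\simeq X_1$. The last assertion follows from Theorem~\ref{Thm:Factor}.
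\end{proof}

\subsection{Application to ball quotients}\label{Subs:Ball}
Let $\varLambda\subset\PU(n,1)$ be a lattice with $n\ge2$. The following is proved in \cite[Theorem~1.3.1]{BU}; see also \cite{BFMS}. The trace field $k$ is totally real. There is an adjoint $k$-form $H$ of $\PU(n,1)$ such that $\varLambda\subset H(k)$ preserves an $\mathfrak o_k$-lattice in $\operatorname{Lie}H$. For each $\sigma\colon k\to\bbr$, the local system $\fg_\sigma=\operatorname{Lie}H\otimes_{k,\sigma}\bbr$ underlies a polarised variation of Hodge structure of weight zero that is compatible with the bracket. We must bound its Hodge types.

\begin{Proposition}\label{Prop:Cusp}
If $\varLambda$ is non-uniform, then every $\fg_\sigma$ is of type $\{(-1,1),(0,0),(1,-1)\}$.
\end{Proposition}

\begin{proof}
Pass to a subgroup of finite index with unipotent cusps. The stabiliser of a cusp is then a lattice in a Heisenberg group, and the toroidal boundary divisor is an abelian variety $A=\bbc^{n-1}/L$, where $L$ is this lattice modulo its centre.

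Let $\fu\subset\fg_{\sigma,\bbc}\cong\mathfrak{sl}_{n+1}$ be spanned by the logarithms of the elements of the stabiliser, and let $N$ be the logarithm of the monodromy around $A$. In a suitable basis, $\fu$ is spanned by the off-diagonal elementary matrices $E_{0j}$ and $E_{jn}$, and $N=E_{0n}$. This holds for $\sigma=\mathrm{id}$, and for all $\sigma$ by conjugation. The weight filtration of $N$ has $W_{-2}=\bbc N$ and $W_{-1}=\fu$, and $W_0$ is the parabolic subalgebra normalising $\fu$. Put $\fh=\fu/\bbc N$. The logarithm induces a homomorphism $\rho\colon L\to\fh$ whose image spans $\fh$.

Schmid's theorems \cite{Sch} give limit filtrations $\rF(w)$ for $w\in\bbc^{n-1}$. They vary holomorphically and horizontally, are equivariant modulo $\exp(\bbc N)$, and define mixed Hodge structures with $W$, in which $N$ has type $(-1,-1)$. The graded pieces are polarisable variations on $A$ with trivial monodromy, so they are constant.

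Deligne's splitting of $\rF(w)$ respects the bracket. It is therefore the eigenspace decomposition of a semisimple element $\delta(w)\in W_0$, whose class modulo $\fu$ is independent of $w$. Such elements are conjugate under $\exp\fu$. So all $\rF(w)$ lie in the orbit $(\exp\fu)\rF$ of $\rF=\rF(0)$.

Projecting this orbit to $\fh/\rF^0\fh$ gives a holomorphic map
\[a\colon\bbc^{n-1}\to\fh/\rF^0\fh,\qquad a(w+l)=a(w)+\rho(l)\quad(l\in L).\]
Its derivative is periodic, hence constant, and it is surjective because $\rho(L)$ spans $\fh$. By horizontality it takes values in $\rF^{-1}\fh/\rF^0\fh$. Therefore $\fh=\rF^{-1}\fh$. Being a real Hodge structure of weight $-1$, it is of type $\{(-1,0),(0,-1)\}$.

Thus $\ad\delta(0)$ has only the eigenvalues $0$ and $-1$ on $\fu$. Conjugate $\delta(0)$ within the parabolic subgroup to a diagonal matrix $(d_0,\dots,d_n)$. Then $d_0-d_j\in\{0,-1\}$ for all $j$, so all differences $d_i-d_j$ lie in $\{-1,0,1\}$. The limit filtration has the same Hodge numbers as the variation, and the proposition follows.
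\end{proof}

\begin{proof}[Proof of Theorem C]
By Proposition~\ref{Prop:Cusp}, the connected period domain $X_\sigma$ of $\fg_\sigma$ is a bounded symmetric domain, and $G=\operatorname{Res}_{k/\bbq}H$ with $X=\prod_\sigma X_\sigma$ is a connected Shimura datum. The period map $\bbb^n\to X$ is holomorphic and $\varLambda$-equivariant, and its coordinate at $\sigma=\mathrm{id}$ is the identity. Let $\varGamma\subset G(\bbq)^+$ be the stabiliser of the $\mathfrak o_k$-lattice preserved by $\varLambda$. This proves (i).

Put $Y=\varLambda\backslash\bbb^n$, and let $f\colon Y\to\varGamma\backslash X$ be the resulting map. If $\varGamma$ is not neat we regard the target as a stack, and apply Theorem~\ref{Thm:Conj} to a finite \'etale covering. Conjugation carries the subbundle of the adjoint bundle on which $k$ acts through $\mathrm{id}$ to the one on which it acts through $\tau|_k$. By Theorem~\ref{Thm:Conj}, the map $\tau f$ therefore identifies $\pi_1(\tau Y)$ with a subgroup $\varLambda'\subset H'(k)$, and the embedding $\tau|_k$ realises $\varLambda'$ as the lattice in $\PU(n,1)$ that uniformises $\tau Y$.

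Pull back the two congruence towers along $f$ and $\tau f$. This shows that the closures of $\varLambda$ and $\varLambda'$ in $H(\bba^f_k)\cong H'(\bba^f_k)$ agree up to conjugation, compatibly with the isomorphism between the \'etale fundamental groups of $Y$ and $\tau Y$.

In particular the adjoint traces of the two groups have the same closure in $\bba_k^f$. For a subfield $k'\subseteq k$ the ring $\bba^f_{k'}$ is closed in $\bba_k^f$ and meets $k$ in $k'$. Hence the traces of $\varLambda'$ generate $k$, and its trace field as a lattice is $\tau(k)$.

Likewise the orders generated by $\Ad\varLambda$ and $\Ad\varLambda'$ have the same completion, namely the $\hat{\mathfrak o}_k$-algebra generated by the common closure. So their principal congruence subgroups of level $\fa$ define corresponding coverings. Under $\tau|_k$ the level $\fa$ becomes $\tau\fa$, which proves (ii).
\end{proof}

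\end{document}
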